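# Simply connected surfaces and symplectic 4-manifolds at bounded distance from the Bogomolov–Miyaoka–Yau line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the geography problem for simply connected complex surfaces of general type outside finitely many lines. There is a constant $C$ such that every pair of positive integers with $2\chi-6\le K^2\le 9\chi-C$ is realized by a simply connected minimal surface. Infinitely many such surfaces lie on the line $K^2=9\chi-65$. We also realize every admissible pair with $0\le c_1^2\le 9\chi-C_\Pi$ by a minimal symplectic 4-manifold, spin or nonspin, with any prescribed finitely presented fundamental group $\Pi$.

## 1. Introduction

For a closed oriented 4-manifold with Euler characteristic $e$ and signature $\sigma$, put
$$\chi=\frac{e+\sigma}{4},\qquad c=2e+3\sigma,\qquad \delta=9\chi-c .$$
We call $\delta$ the *defect*. Note that $\sigma=c-8\chi=\chi-\delta$. For a complex surface, $\chi=\chi(\mathcal O)$ and $c=K^2$.

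A minimal surface of general type has $\chi,c>0$ and satisfies the Noether and Bogomolov–Miyaoka–Yau (BMY) inequalities
$$2\chi-6\le c\le 9\chi .$$
If $\delta=0$, the surface is a ball quotient and has infinite fundamental group. A simply connected minimal symplectic 4-manifold has $c\ge0$, and conjecturally $c\le 9\chi$. The *geography problem* asks which pairs $(\chi,c)$ occur. For simply connected manifolds the difficulty lies near the BMY line.

### Previous results

**Complex surfaces.** Persson [Pe] realized by simply connected minimal surfaces of general type all pairs of positive integers with
$$2\chi-6\le c\le 8(\chi-\kappa\chi^{2/3}), \tag{1}$$
where $\kappa$ is an absolute constant. Simply connected examples of positive signature were found by Moishezon–Teicher [MT], Chen [Ch1] and Persson–Peters–Xiao [PPX], with $c/\chi$ bounded away from $9$.

Roulleau and Urzúa [RU] proved that $c/\chi$ can be arbitrarily close to $9$, but the defects of their surfaces tend to infinity. Rito and Roulleau [RR] constructed an infinite sequence of surfaces with $\delta=18$ and conjectured that all of them are simply connected.

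**Symplectic manifolds.** The Baldridge–Kirk manifold [BK1], with $(\chi,c)=(1,6)$, was a basic building block in [ABBKP]. That paper and [AP1] realize all pairs with $0\le c\le8\chi-1$ by simply connected minimal symplectic manifolds. Spin manifolds of negative signature are treated in [PS], and Baykur [Ba] has settled signature zero for $\chi\ge2$. Slopes approaching $9$ with arbitrary fundamental group appear in [BK2].

In positive signature, the known results leave open a region of unbounded width. For example, for even $s\ge 0$ let $\Lambda_s$ be the least positive odd integer with the following property. For every odd $q\ge\Lambda_s$, the form $sE_8\oplus qH$ is realized by infinitely many symplectic and infinitely many nonsymplectic irreducible simply connected 4-manifolds. The symplectic BMY conjecture implies $\Lambda_s\ge 8s-1$. The known upper bounds are $8s+O(s^{6/7})$ [APU] and, assuming Cramér's conjecture on prime gaps, $8s+O(s^{4/5}\log^2s)$ [FHP].

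To my knowledge, no sequence with bounded defect and $\chi\to\infty$ had been proved to be simply connected, in either category.

### New results

**Theorem A.** There is a simply connected minimal complex projective surface of general type with invariants $(\chi,c)$ in each of the following cases:

1. $\chi=117n+15$ and $c=9\chi-65$, for any $n\ge1$;
2. $\chi$ and $c$ are any integers with $\tfrac{15}{2}\chi+1400\le c\le 9\chi-1000$.

For large $\chi$, the region in part 2 overlaps Persson's region (1). This gives the following.

**Corollary.** All but finitely many pairs of positive integers with $2\chi-6\le c\le9\chi-1000$ are realized by simply connected minimal surfaces of general type. Hence there is a constant $C$ such that all pairs of positive integers with $2\chi-6\le c\le 9\chi-C$ are so realized.

**Theorem B.** For every finitely presented group $\Pi$ there is a constant $C_\Pi$ with the following property. Let $\chi,c$ be integers with $0\le c\le 9\chi-C_\Pi$.

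1. There is a closed minimal symplectic 4-manifold with invariants $(\chi,c)$, fundamental group $\Pi$, and odd intersection form.
2. If $c\equiv 8\chi\pmod{16}$, there is also a spin one.

If $\Pi=1$, each of these manifolds is homeomorphic to infinitely many pairwise nondiffeomorphic minimal symplectic manifolds, and in part 1 the constant $233$ suffices. Moreover, $\Lambda_s\le 8s+O(1)$.

The congruence in part 2 is necessary, by Rokhlin's theorem. By Freedman's classification [Fr], every closed simply connected smooth 4-manifold with $b^+$ odd and $0\le c\le9\chi-C_1$ is therefore homeomorphic to a minimal symplectic manifold.

The constants are not optimized. We do not settle the remaining lines, nor the symplectic BMY conjecture.

### Method

We construct a surface $X$ with $\delta=0$ that fibres over an elliptic curve $T$ and has an involution covering $-1$. Unramified base change increases $\chi$ at no cost in defect. Dividing by the involution makes the base rational, at a cost confined to four fibres. Twisting by fibrewise automorphisms, again at bounded cost, turns one fibre into a tree of rational curves. That fibre kills the fundamental group.

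Base change of fibred ball quotients was used in geography by Sommese [So] and Chen [Ch2], without simple connectivity. Singular ball quotients whose resolutions have constant defect appear in [RR]. Our branched covers follow Hirzebruch's construction from elliptic curves on abelian surfaces [Hi, BHH], with branching orders suggested by the lattices of Deligne and Mostow [DM]. The proofs use neither uniformization nor computer calculation.

## 2. A fibred surface of defect zero

### The arrangement

Let $\omega=e^{2\pi i/3}$ and $E=\mathbb C/\mathbb Z[\omega]$. Multiplication by $\omega$ fixes exactly the points $0,p,2p=-p$, where $p=1/(1-\omega)$. It permutes the three points of order two cyclically.

Choose an isogeny $\psi:T\to E$ of degree $2$ and a point $\tau\in E[2]\setminus\psi(T[2])$. Put
$$\varphi(t)=3\psi(t)+\tau .$$
Then $\varphi$ is unramified of degree $18$ and satisfies $\varphi(-t)=-\varphi(t)$. It maps $T[2]$ into $E[2]\setminus\{0\}$.

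On $A=E\times T$, with coordinates $(x,t)$, consider the six sections
$$C_j=\{x=jp\},\qquad \Gamma_j=\{x=\omega^j\varphi(t)\},\qquad j=0,1,2,$$
and let $\Delta$ be their sum. Two of them meet only at points $(jp,t)$ with $\varphi(t)=jp$. There are $N=54$ such points. Each is an ordinary quadruple point, with branches $C_j,\Gamma_0,\Gamma_1,\Gamma_2$. Every section has square zero, so $\Delta^2=12N$.

Let $\Sigma=\varphi^{-1}\{0,\pm p\}$ be the projection of these points to $T$. It is symmetric under $-1$ and disjoint from $T[2]$.

### The cover

Let $G=(\mathbb Z/3)^2$, written additively, with basis $\alpha,\beta$. Put $\gamma=\beta-\alpha$. Label the curves as follows.

| curve | $C_0$ | $C_1$ | $C_2$ | $\Gamma_0$ | $\Gamma_1$ | $\Gamma_2$ |
|---|---|---|---|---|---|---|
| label | $\gamma$ | $\beta$ | $\beta$ | $\alpha$ | $\alpha$ | $-\alpha$ |

The labels sum to zero. The involution $-1$ of $A$ exchanges $C_1$ and $C_2$ and preserves the other four curves, so it preserves the labelling.

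**Lemma 1.** There is a homomorphism $\nu:H_1(A\setminus\Delta)\to G$, invariant under the involution, that sends the meridian of each curve to its label.

*Proof.* Consider the exact sequence
$$H^1(A\setminus\Delta;G)\to H^2(A,A\setminus\Delta;G)\cong G^6\to H^2(A;G).$$
It shows that prescribed values on the meridians are attained exactly when the correspondingly weighted sum of the six curve classes vanishes.

The curve $\Gamma_j$ is a fibre of $(x,t)\mapsto x-\omega^j\varphi(t)$. Since $\varphi^*=3\psi^*$ on $H^1$, this map agrees with the projection to $E$ on $H^1(\,\cdot\,;\mathbb Z/3)$. By taking cup products, it also agrees on $H^2(\,\cdot\,;\mathbb Z/3)$. Thus all six curves have the same class modulo $3$, and the weighted sum vanishes.

Finally, average the resulting homomorphism over the involution. This is possible because $2$ is invertible modulo $3$. ∎

Let $\hat A$ be the blow-up of the $N$ quadruple points, with total exceptional divisor $\mathcal E$. Let $\pi:X\to\hat A$ be the normal projective $G$-cover defined by $\nu$.

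The meridian of an exceptional curve is the sum of four meridians. Its label is therefore $\gamma+\alpha=\beta$ at the points on $C_0$, and $\alpha+\beta$ at the points on $C_1$ or $C_2$. At every node of the branch divisor, the two labels form a basis of $G$. So $\pi$ has the local form $(u,v)\mapsto(u^3,v^3)$ there, and $X$ is smooth.

The complement of the branch divisor has Euler characteristic $3N$. The smooth part of the branch divisor has Euler characteristic $-4N-2N$, and there are $4N$ nodes. Also,
$$K_X\equiv\pi^*\big(\mathcal E+\tfrac23(\Delta-4\mathcal E)+\tfrac23\mathcal E\big)=\pi^*\big(\tfrac23\Delta-\mathcal E\big),$$
where $\Delta$ denotes the total transform. Hence
$$e(X)=27N-18N+4N=702,\qquad K_X^2=9\big(\tfrac49\cdot12N-N\big)=2106. \tag{2}$$
In particular $\delta(X)=0$.

Because $\nu$ is invariant, $-1$ lifts to $X$ and its lifts commute with $G$. Together with $G$ they form an abelian group of order $18$,
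$$H=G\oplus\langle\iota\rangle,\qquad 2\iota=0 .$$
We call the elements of $H\setminus G$ *odd*.

### The fibration

Let $f:X\to T$ be the projection. It is $G$-invariant, and $f\circ\iota=-f$. We record four facts.

**(X1)** Over $T\setminus\Sigma$, the map $f$ is smooth. Its fibres there are connected $G$-covers of $E$ branched at six points, so they have genus $19$. A fibre over $\Sigma$ consists of a reduced cover of $E$ and a curve of multiplicity three. The latter is a cyclic triple cover of an exceptional curve, branched at four points, and has genus $2$. Thus every fibre has a component of multiplicity one, and no fibre contains a rational curve.

**(X2)** On a smooth fibre $F$, the points with nontrivial stabilizer in $G$ are the $18$ points over the branch points. Six have label $\alpha$, three have label $-\alpha$, six have label $\beta$, and three have label $\gamma$. At each point the label generates the stabilizer. We normalize the action, composing it with $g\mapsto-g$ if necessary, so that *the label acts on the tangent line by $\omega^2$*.

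**(X3)** Suppose $F$ lies over $t\in T[2]$. Then $\iota$ fixes the twelve points of $F$ with labels $\pm\alpha$ or $\gamma$, acting by $-1$ on their tangent lines. No odd element fixes any other point of $F$.

Indeed, the fixed points of $-1$ on $E$ are $0,\varphi(t),\omega\varphi(t),\omega^2\varphi(t)$, which are the branch points with these labels. Each has three preimages. The involution $\iota$ fixes one of the three, and hence all three, because it commutes with $G$.

**(X4)** Let $R\subset X$ be the reduced preimage of the strict transform of one of the six sections. Then $R\to T$ has degree $3$. By the local form at the nodes, it is totally ramified over each point of $\Sigma$ where that section passes through a quadruple point. There are at least $18$ such points.

## 3. Twisted base change

We use the following standard lemma; compare [No, Lemma 1.5].

**Lemma 2.** Let $Y\to\mathbb P^1$ be a fibration of a smooth projective surface with connected fibres. Suppose that in every fibre the multiplicities of the components have greatest common divisor one. Then $\pi_1(F)\to\pi_1(Y)$ is onto for a smooth fibre $F$.

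*Proof.* Let $Y^\circ\to U$ be the bundle of smooth fibres. The map $\pi_1(Y^\circ)\to\pi_1(Y)$ is onto. So the image of $\pi_1(F)$ is normal in $\pi_1(Y)$, and the quotient is a quotient of $\pi_1(U)$. It is generated by loops around the punctures. The meridian of a fibre component of multiplicity $m$ kills the $m$-th power of the corresponding loop. By hypothesis, each loop therefore dies. ∎

Write $V_d$ for the cyclic quotient singularity $\frac1d(1,1)$, and $A_{d-1}$ for $\frac1d(1,-1)$. The following table assigns numbers $\chi(h)$ and $\delta(h)$ to ten elements $h\in H$. All its entries are derived in the proof of Proposition 3.

| $h$ | singularities | genus of $F/\langle h\rangle$ | $c(h)$ | $e(h)$ | $\chi(h)$ | $\delta(h)$ |
|---|---|---|---|---|---|---|
| $\iota$ | $12A_1$ | 7 | 36 | 36 | 6 | 18 |
| $\iota+\alpha$ | $6V_6+3A_5+A_1$ | 0 | 44 | 60 | 26/3 | 34 |
| $\iota+\beta$ | $3V_3+4A_1$ | 2 | 59 | 41 | 25/3 | 16 |
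| $\iota+\gamma$ | $3V_6+3A_1$ | 2 | 52 | 40 | 23/3 | 17 |
| $\alpha$ | $3V_3+6A_2$ | 4 | 47 | 45 | 23/3 | 22 |
| $-\alpha$ | $6V_3+3A_2$ | 4 | 46 | 42 | 22/3 | 20 |
| $\beta$ | $6A_2$ | 5 | 48 | 40 | 22/3 | 18 |
| $-\beta$ | $6V_3$ | 5 | 46 | 34 | 20/3 | 14 |
| $\gamma$ | $3A_2$ | 6 | 48 | 32 | 20/3 | 12 |
| $-\gamma$ | $3V_3$ | 6 | 47 | 29 | 19/3 | 10 |

**Proposition 3.** Let $n\ge1$, and let $h_1,\dots,h_r$ be elements from the table, with repetitions allowed. Suppose that they generate $H$, sum to zero, and include $\iota+\alpha$. Suppose also that the number $k$ of odd entries satisfies $4\le k\le4n$.

Then there is a simply connected minimal surface $Y$ of general type, with a genus $19$ fibration over $\mathbb P^1$, such that
$$\chi(Y)=117n-18+\sum_i\chi(h_i),\qquad \delta(Y)=-18+\sum_i\delta(h_i). \tag{3}$$

*Proof.* **Step 1: the base curve.** Let $q:T\to T/\pm1=\mathbb P^1$ be the quotient map, and let $Q$ be its set of four branch points.

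An isogeny $T'\to T$ of degree $n$ induces a rational map $T'/\pm1\to T/\pm1$ of degree $n$. Over $Q$, this map has exactly four unramified points and $2n-2$ simple ramification points. It has no other ramification. Its four monodromy permutations are thus products of disjoint transpositions, $2n-2$ in all.

The number $k$ is even because the $h_i$ sum to zero, and $(k-4)/2\le 2n-2$. Split off $(k-4)/2$ of the transpositions as separate factors, and assign them to new branch points outside $Q\cup q(\Sigma)$. The monodromy remains transitive, and its product and total ramification are unchanged. The Riemann existence theorem gives a map $\rho:\mathbb P^1\to\mathbb P^1$ of degree $n$, unramified over $q(\Sigma)$. Exactly $k$ points of $\rho^{-1}(Q)$ are unramified, and the others have index two.

Assign the odd $h_i$ to these $k$ points. Assign the remaining $h_i$ to distinct points outside $\rho^{-1}(Q\cup q(\Sigma))$. Let $z_i$ be the point carrying $h_i$, and let $m_i$ be the order of $h_i$.

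There is a connected $H$-cover $B\to\mathbb P^1$ with these local monodromies. Thus $h_i$ generates the stabilizer of each point over $z_i$, and acts on its tangent line by $e^{2\pi i/m_i}$.

The double cover $B/G\to\mathbb P^1$ has the same branch points as the normalized pullback of $q$ by $\rho$, so the two are isomorphic. We obtain a $G$-invariant map $\theta:B\to T$ with $\theta\circ\iota=-\theta$. It has degree $9n$ and is unramified over $\Sigma$.

**Step 2: the surface.** The fibre product $X_B=X\times_TB$ is smooth, since $f$ and $\theta$ have no common critical value. The group $H$ acts on it diagonally. Let $Y$ be the minimal resolution of $X_B/H$. It fibres over $B/H=\mathbb P^1$. Away from the $z_i$, its fibres are fibres of $f$.

Let $b\in B$ lie over $z_i$, and write $h=h_i$, $m=m_i$. The fibre $F$ of $X_B$ over $b$ is smooth, and $\langle h\rangle$ acts faithfully on it. If $h$ is odd, then $\theta(b)\in T[2]$. In particular, $H$ acts on $X_B$ freely outside a finite set.

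The singular points over $z_i$ correspond to the $\langle h\rangle$-orbits in $F$ with stabilizer of order $d>1$. The generator $(m/d)h$ of such a stabilizer acts by $e^{2\pi i/d}$ in the base direction. The singularity is $V_d$ if it acts on the tangent line of $F$ by the same number, and $A_{d-1}$ if it acts by the inverse.

For $h\in G$ and $h=\iota$, the singularities in the table follow directly from (X2) and (X3). The other three cases are as follows.

- **$h=\iota+\alpha$.** It acts by $-\omega^2=e^{2\pi i/6}$ at the six points labelled $\alpha$, and by the inverse at the three points labelled $-\alpha$. The three points labelled $\gamma$ form one orbit with stabilizer $\langle\iota\rangle$.
- **$h=\iota+\beta$.** The six points labelled $\beta$ form three orbits, and $2h=-\beta$ acts there by $\omega$. The twelve fixed points of $\iota$ form four orbits.
- **$h=\iota+\gamma$.** It acts by $e^{2\pi i/6}$ at the three points labelled $\gamma$. The other nine fixed points of $\iota$ form three orbits.

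The genus column follows from the Riemann–Hurwitz formula. In particular, for $h=\iota+\alpha$,
$$36=6(2g-2)+9\cdot5+3\cdot 1,$$
so $g=0$.

The fibre of $Y$ over $z_i$ consists of the central curve $F/\langle h\rangle$, with multiplicity $m$, and one chain of rational curves for each singularity. The chains are disjoint, and each meets the central curve once.

**Step 3: invariants.** Put $w=-2+\sum(1-1/m_i)$, so that $2g(B)-2=18w$. The map $X_B\to X$ has degree $9n$. Its ramification divisor consists of $18w$ smooth fibres, counted with multiplicity. By (2),
$$\tfrac1{18}K_{X_B}^2=1053n+72w,\qquad \tfrac1{18}e(X_B)=351n+36w .$$

To obtain $(K_Y^2,e(Y))$, add the usual correction for each singular point:
$$V_d:\ \Big(-\frac{(d-2)^2}{d},\ 2-\frac1d\Big),\qquad A_{d-1}:\ \Big(0,\ d-\frac1d\Big).$$
Define $(c(h),e(h))$ to be $(1-1/m)(72,36)$ plus the corrections in the row of $h$. This gives the tabulated values, and
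$$K_Y^2=1053n-144+\sum c(h_i),\qquad e(Y)=351n-72+\sum e(h_i).$$
Set $\chi(h)=(c(h)+e(h))/12$ and $\delta(h)=9\chi(h)-c(h)$. Noether's formula gives (3). Note that $K_Y^2>0$.

**Step 4: simple connectivity.** We check the hypothesis of Lemma 2. Away from the $z_i$, it holds by (X1).

At a point over $z_i$ with stabilizer of order $d$, choose coordinates $(u,s)$ on $X_B$ that diagonalize the action, with $s^m$ a coordinate on $\mathbb P^1$. The image of the disc $\{u=0\}$ is parametrized by $s^d$. Its lift to $Y$ has intersection number $m/d$ with the fibre. So the greatest common divisor of the multiplicities divides $m/d$.

Every row of the table has a point with $d=m$, except the row $\iota+\beta$. In that row $m/d$ takes both values $2$ and $3$. Lemma 2 therefore applies.

The fibre belonging to $\iota+\alpha$ is a tree of smooth rational curves. It has a simply connected regular neighbourhood, and this neighbourhood contains the nearby smooth fibres. So the surjection $\pi_1(F)\to\pi_1(Y)$ is trivial, and $\pi_1(Y)=1$.

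**Step 5: minimality.** We first show that no fibre contains a $(-1)$-curve. By (X1) and the table, the only rational fibre components are the curves in the resolution chains and the central curves for $\iota+\alpha$. The former have square at most $-2$. A central curve $Z$ of the latter kind has multiplicity $6$ and meets ten other components. Hence $6Z^2\le-10$, and $Z^2\ne-1$.

Next, the pullback of $dx\wedge dt$ to $X_B$ is nonzero and $H$-invariant. Since quotient singularities are rational, it defines a holomorphic 2-form on $Y$. Any $(-1)$-curve lies in the zero divisor of this form. The horizontal components of that divisor come from the six curves $R$ of (X4). We show that none of them is rational.

The curves $R$ over $C_1$ and $C_2$ are exchanged by every odd element. So the stabilizer of any component of their pullbacks to $X_B$ lies in $G$. The normalization of its image in $Y$ then maps onto $T$, and is not rational.

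Each of the other four curves $R$ is $H$-invariant, so the corresponding curve $\bar R\subset Y$ has degree $3$ over $\mathbb P^1$. Near a point of $\rho^{-1}(q(\Sigma))$, the fibration of $Y$ is isomorphic to that of $X$. By (X4), $\bar R$ therefore has a single, totally ramified branch over at least nine points. It is thus irreducible, and its geometric genus satisfies $2g-2\ge-6+18$.

So $Y$ is minimal. Since $p_g(Y)>0$ and $K_Y^2>0$, it is of general type. ∎

## 4. Proof of Theorem A

**Part 1.** The list
$$L_0=(\iota+\alpha,\ \iota+\beta,\ \iota+\beta,\ \iota+\gamma)$$
generates $H$, and its sum is $\alpha+2\beta+\gamma=0$. It satisfies the hypotheses of Proposition 3 for every $n\ge1$. The resulting surface $Y_n$ has
$$\chi=117n-18+\frac{26+25+25+23}{3}=117n+15,$$
$$\delta=-18+34+16+16+17=65 .$$

**Part 2.** We append to $L_0$ blocks whose entries sum to zero. The following blocks add the indicated amounts to $(\chi,\delta)$.

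| block | adds | block | adds |
|---|---|---|---|
| $(\iota,\iota)$ | $(12,36)$ | $(\gamma,-\gamma)$ | $(13,22)$ |
| $(\gamma,\gamma,\gamma)$ | $(20,36)$ | $(-\gamma,-\gamma,-\gamma)$ | $(19,30)$ |
| $(\alpha,-\alpha)$ | $(15,42)$ | $(\beta,-\beta)$ | $(14,32)$ |
| $(-\beta,-\beta,-\beta)$ | $(20,42)$ | $(\iota,\iota+\gamma,-\gamma)$ | $(20,45)$ |

Let $(\chi,c)$ be as in the theorem. Then
$$1000\le\delta\le\tfrac32\chi-1400 .$$

Every even integer at least $72$ is a sum of numbers from $\{22,30,32,36,42\}$. It suffices to check the eleven values $72,74,\dots,92$, which are
$$2\cdot36,\quad 32+42,\quad 2\cdot22+32,\quad 36+42,\quad 2\cdot22+36,\quad 22+2\cdot30,$$
$$2\cdot42,\quad 2\cdot22+42,\quad 4\cdot22,\quad 3\cdot30,\quad 2\cdot30+32 .$$
Since $\delta-869\ge131$, we can append blocks of total defect $\delta-869$. We do this using the block of defect $45$ at most once, and no other block with odd entries.

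Now, for $0\le j\le13$ and $0\le i\le8$, append also:

- $j$ blocks $(\gamma,\gamma,\gamma)$ and $13-j$ blocks $(\iota,\iota)$;
- $i$ blocks $(-\beta,-\beta,-\beta)$ and $8-i$ blocks $(\alpha,-\alpha)$.

These add $13\cdot36+8\cdot42=804$ to the defect. The total defect is then $65+(\delta-869)+804=\delta$, for all $i$ and $j$.

Let $x$ be the total contribution of all appended blocks to $\chi$. It equals a constant plus $8j+5i$, and
$$8j+5i\equiv8(j-14i)\pmod{117}.$$
The number $j-14i$ takes $126$ consecutive values, and $8$ is a unit modulo $117$. So we can choose $i$ and $j$ to make
$$n=\frac{\chi-15-x}{117}$$
an integer.

Every block contributes at most two thirds as much to $\chi$ as to $\delta$. Hence $x\le\frac23(\delta-65)<\chi-976$, which gives $n\ge8$. The list has at most $4+2+26=32\le4n$ odd entries. Proposition 3 now gives the required surface. ∎

## 5. Spin surfaces of constant defect

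For the spin part of Theorem B we need a second family. Its members need not be simply connected.

**Proposition 4.** For each $n\ge1$ there is a smooth projective spin surface $Y_n'$ with
$$\chi=8192n+256,\qquad\delta=2304 .$$
It has a fibration over $\mathbb P^1$ whose smooth fibre $F$ is connected and has genus independent of $n$. The map $\pi_1(F)\to\pi_1(Y_n')$ is onto.

*Proof.* **The arrangement.** On $E\times E$, consider the homomorphisms to $E$
$$\lambda_0=x+y,\quad\lambda_1=x,\quad\lambda_2=y,\quad\lambda_3=x-y,\quad\lambda_4=x+\omega y .$$
Any two of $\lambda_1,\dots,\lambda_4$ have unit determinant. Their kernels are therefore four elliptic curves meeting only at $0$, pairwise transversally. This is Hirzebruch's arrangement [Hi]. The four curves contain $13$ of the $16$ two-torsion points. Let $\tau'$ be one of the other three.

Pull back the fibration $\lambda_0$ by an isogeny $E_n\to E$ of degree $n$. This gives an abelian surface $J_n$, a fibration $J_n\to E_n$, and an isogeny $\epsilon:J_n\to E\times E$ of degree $n$.

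Pull back the four curves by $z\mapsto4\epsilon(z)+\tau'$. The resulting arrangement is symmetric under $-1$ and misses $J_n[2]$. It descends to a divisor $D=D_1+\dots+D_4$ on the Kummer K3 surface $S$ of $J_n$. Each $D_i$ is a disjoint union of smooth elliptic curves. The singularities of $D$ are $M=128n$ ordinary quadruple points, and $D^2=12M$.

The function $u_i=\wp\circ\lambda_i\circ\epsilon$ defines a morphism $S\to\mathbb P^1$. Let $\Phi_i$ be its polar divisor. The sixteen solutions $v\in E$ of $4v=\lambda_i(\tau')$ have order $8$, and so form eight pairs $\pm v$. Hence there is a polynomial $P_i$ of degree $8$ with
$$\operatorname{div}P_i(u_i)=D_i-8\Phi_i .$$

**The cover.** Adjoin fourth roots $w_i$ of the functions $P_i(u_i)$ to $\mathbb C(S)$, and take the subfield fixed by $(w_i)\mapsto(-w_i)$. Its Galois group over $\mathbb C(S)$ is
$$G'=(\mathbb Z/4)^4/\langle(2,2,2,2)\rangle,$$
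of order $128$. Let $\hat S$ be the blow-up of the quadruple points, with exceptional divisor $\mathcal E$. Let $\pi:Y_n'\to\hat S$ be the normalization of $\hat S$ in this field.

The cover is branched exactly along $\mathcal E$ and the strict transforms of the $D_i$. The inertia group along $D_i$ is generated by the $i$-th basis vector and has order $4$. Along $\mathcal E$ it is generated by $(1,1,1,1)$ and has order $2$. At each node of the branch divisor, the two inertia groups intersect trivially. So the local form is $(u,v)\mapsto(u^4,v^2)$, and $Y_n'$ is smooth.

As in Section 2,
$$e=128(24+3M)-32\cdot4M-64\cdot2M+16\cdot4M=3072+192M,$$
$$K^2=128\big(\tfrac34D-\tfrac32\mathcal E\big)^2=576M .$$
These give the stated values of $\chi$ and $\delta$.

**The spin condition.** Let $R_i$ and $R_{\mathcal E}$ be the reduced ramification divisors. Since $K_{\hat S}=\mathcal E$ and $\pi^*\mathcal E=2R_{\mathcal E}$,
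$$K_{Y_n'}\sim3(R_1+R_2+R_3+R_4+R_{\mathcal E}).$$
The function $w_1w_2w_3/w_4$ is defined on $Y_n'$, and its divisor is
$$R_1+R_2+R_3-R_4+R_{\mathcal E}-2\pi^*(\Phi_1+\Phi_2+\Phi_3-\Phi_4).$$
So $K_{Y_n'}$ is divisible by two, and $Y_n'$ is spin.

**The fibration.** Consider $Y_n'\to\hat S\to E_n/\pm1=\mathbb P^1$. A general fibre of $\hat S$ is a translate of $\ker\lambda_0$. It meets $D_1,\dots,D_4$ transversally in $16,16,64,48$ points, respectively. The inertia groups at these points generate $G'$. Its preimage $F$ is therefore connected, and the genus of $F$ is greater than one and independent of $n$.

Every fibre of $\hat S$ has a component of multiplicity one that is not in the branch divisor. In the four singular Kummer fibres, take a $(-2)$-curve coming from $J_n[2]$. In any other fibre, take the elliptic component. So every fibre of $Y_n'$ has a component of multiplicity one, and Lemma 2 applies. ∎

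## 6. Proof of Theorem B

### Standard tools

A *nucleus* is a regular neighbourhood of a cusp fibre and a section in an elliptic K3 surface. Call a symplectic torus *good* if it is a regular fibre in an embedded nucleus.

The cusp and the section kill the fundamental group of the boundary of a tubular neighbourhood of a good torus, within the complement of the torus. In particular, removing a good torus does not change $\pi_1$. The K3 surface contains three disjoint nuclei [GM]. It has a symplectic form for which their three tori, and the section of the first, are symplectic [Go].

We use the following published results.

**(S1)** Under symplectic sum along square-zero surfaces of genus $g\ge1$, the signature is additive, and each of $\chi$ and $\delta$ is the sum of its two values plus $g-1$. A sum of spin manifolds is spin for a suitable gluing [Go, Proposition 1.2]. A sum of minimal manifolds is minimal [Us].

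**(S2)** Let $W$ be a minimal symplectic 4-manifold with a good torus, and let $\chi',c'$ be integers with $0\le c'<8\chi'$. Then some symplectic sum of $W$ along that torus is minimal, has fundamental group $\pi_1(W)$ and odd intersection form, and has invariants $(\chi(W)+\chi',\,c(W)+c')$ [AP1, Theorem 2; ABBKP, Theorem 23]. If $W$ is spin and $c'\equiv8\chi'\pmod{16}$, the sum can instead be chosen spin [AP2, Theorem 9; see also FHP, §4].

**(S3)** For every finitely presented $\Pi$, there is a closed spin symplectic 4-manifold $W_\Pi$ with $\pi_1=\Pi$, $c=0$, and a good torus. This is Gompf's construction [Go, Theorem 4.1], carried out with K3 summands. The good torus lies in an unused nucleus.

Spin manifolds are automatically minimal.

### Killing the fundamental group

Let $g$ be the fibre genus in Proposition 4. Perform knot surgery [FS] on K3, along the torus of the first nucleus, with a fibred knot of genus $g-1$. The result $Z_g$ is simply connected, spin and symplectic, with $\chi=2$ and $\delta=18$.

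The section becomes a symplectic surface of genus $g-1$ and square $-2$; compare [FHP, §3]. Resolve its intersection with a regular elliptic fibre. This gives a symplectic surface $F'$ of genus $g$ and square zero. The cusp fibre is a sphere meeting $F'$ once, so $\pi_1(Z_g\setminus F')=1$. The other two nuclei are disjoint from $F'$.

Let $M_n$ be a spin symplectic sum of $Y_n'$ and $Z_g$ along $F$ and $F'$. By van Kampen's theorem, $\pi_1(M_n)$ is the quotient of $\pi_1(Y_n')$ by the normal closure of the image of $\pi_1(F)$. It is trivial by Proposition 4. The manifold $M_n$ has two good tori in disjoint nuclei.

If $\Pi=1$, let $W_0$ be K3 and let $W_n=M_n$ for $n\ge1$. Otherwise let $W_0=W_\Pi$, and let $W_n$ be a spin sum of $M_n$ and $W_\Pi$ along good tori.

In both cases every $W_n$ is spin, has fundamental group $\Pi$, and contains a good torus. Also $c(W_0)=0$. For $n\ge1$, the defect $\delta(W_n)$ is a constant $\delta_*$, and the signatures form an increasing arithmetic progression. Put
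$$s_*=\max_{n\ge1}\big(\sigma(W_n)-\sigma(W_{n-1})\big),\qquad C_\Pi=\delta_*+\tfrac98s_* .$$

### Filling the region

Suppose $c\ge0$ and $\delta=9\chi-c\ge C_\Pi$. Put $\sigma=c-8\chi$, and let $n\ge0$ be least with $\sigma(W_n)>\sigma$. Define
$$s=\sigma(W_n)-\sigma,\qquad\chi'=\chi-\chi(W_n),\qquad c'=c-c(W_n).$$
Then $c'=8\chi'-s<8\chi'$.

If $n=0$, then $c'=c\ge0$. If $n\ge1$, then $s\le s_*$ and $\chi'=\delta-\delta_*-s$, so
$$c'=8(\delta-\delta_*)-9s\ge0 .$$
If $16$ divides $\sigma$, then it divides $s$, by Rokhlin's theorem for $W_n$. Applying (S2) to $W_n$ proves parts 1 and 2.

For the explicit constant, take $\Pi=1$ and use the surfaces $Y_n$ of Theorem A(1) in place of $Y_n'$, with $g=19$. The sums $M_n$ are simply connected, and they are minimal by (S1). They have
$$\delta_*=65+18+18=101,\qquad\sigma(M_n)=117n-66 .$$
Thus $s_*=117$, and $\delta_*+\frac98s_*<233$.

### Infinitely many smooth structures

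Let $\Pi=1$, and let $W$ be one of the manifolds just constructed. It has $b^+>1$ and still contains an unused nucleus, with good torus $T_0$.

By [FS], knot surgery along $T_0$ with a knot $J$ gives a manifold homeomorphic to $W$. Its Seiberg–Witten invariant is that of $W$, which is nonzero by Taubes's theorem, multiplied by the Alexander polynomial of $J$ in the variable $\exp(2[T_0])$.

The number of lattice points in the convex hull of the basic classes is a diffeomorphism invariant. It tends to infinity with the degree of the Alexander polynomial. For nontrivial fibred $J$, the surgery is a symplectic sum with an aspherical manifold, so the result is symplectic and minimal. This gives infinitely many pairwise nondiffeomorphic minimal symplectic manifolds.

Knots with nonmonic Alexander polynomial give, in the same way, infinitely many nonsymplectic manifolds [FS]. In the spin case all these manifolds are irreducible. Indeed, a nonzero Seiberg–Witten invariant forces one summand of any connected sum decomposition to have $b^+=0$. That summand is spin, so it is a homotopy sphere by Donaldson's theorem.

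Finally, the form $sE_8\oplus qH$, with $s\ge0$ even and $q$ odd, has $c>0$ and $\delta=(q+1-8s)/2$. It is therefore realized as above whenever $q\ge8s+2C_1-1$. Hence $\Lambda_s\le8s+O(1)$. ∎
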